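\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}

\begin{document}
\title[Growth of Sobolev norms for defocusing waves]{Growth of Sobolev norms for all localized solutions of defocusing wave equations in dimensions one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing wave equation on the line with an odd power nonlinearity, and the defocusing cubic wave equation in the plane. For every nonzero smooth compactly supported initial datum, we prove that the high Sobolev norms of the solution tend to infinity. They grow at least like a power of $t$ on the line and like a power of $\log t$ in the plane. These are the only energy subcritical equations with an odd power for which such data can lead to growth. We also obtain polynomial growth for generic smooth data in the plane.
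\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
This paper deals with real valued solutions of
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u+u^p=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad x\in\R^d,
\end{equation}
where $p\geq3$ is an odd integer. The conserved energy controls one derivative of $u$, and we ask whether the higher derivatives stay bounded in $L^2$. For smooth compactly supported data we answer this question in all the energy subcritical cases that are not covered by the known decay estimates. In these cases the zero solution is the only one whose Sobolev norms all stay bounded.

\subsection{Sobolev norms of solutions with compactly supported data}
Equation \eqref{NLW} is energy subcritical when $d\leq2$ or $(d,p)=(3,3)$. Smooth data supported in $\{|x|\leq R\}$ then give a global smooth solution, supported in $\{|x|\leq R+|t|\}$ (see e.g.\ \cite{St2}). Its energy
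$$
E_0=\int_{\R^d}e\,dx,\qquad e=\tfrac12(\partial_tu)^2+\tfrac12|\nabla u|^2+F,\qquad F=\frac{u^{p+1}}{p+1},
$$
does not depend on time. For integers $k\geq1$, the linear energy inequality and the tame product estimate give
\begin{equation}\label{tame}
\|u(t)\|_{\dot H^{k+1}}\leq C_k+C_k\int_0^t\|u(\tau)\|_{L^\infty}^{p-1}\|u(\tau)\|_{\dot H^k}\,d\tau .
\end{equation}
The function $\|u(t)\|_{L^\infty}^{p-1}$ is integrable for $(d,p)=(3,3)$ by a theorem of Strauss \cite{St1}, and for $d=2$, $p\geq5$ by the sharp decay estimate of Wei and Yang \cite{WY2}. In these cases all the norms $\|u(t)\|_{\dot H^s}$, $s\geq1$, are bounded. The remaining cases are
\begin{equation}\label{cases}
d=1,\quad p=3,5,7,\dots\qquad\text{and}\qquad d=2,\quad p=3 .
\end{equation}
Here $u$ still decays, by \cite{LT,WY1,WY2}. The known rates are too slow for \eqref{tame}, which only yields polynomial upper bounds such as $\|u(t)\|_{\dot H^k}\lesssim (1+t)^{k-1}$. Our main result gives lower bounds. Set
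$$
\sigma(t)=t\quad\text{if }d=1,\qquad \sigma(t)=\log t\quad\text{if }d=2,\qquad s_p=\frac{p+1}{p-1}.
$$

\begin{theorem}\label{main}
Assume \eqref{cases} and let $u$ solve \eqref{NLW} with $u_0,u_1\in C_c^\infty(\R^d)$ not both zero. Let $s>s_p$ and $\alpha<\frac{s-s_p}{p+3}$. Then there is $c>0$ such that
$$
\|u(t)\|_{\dot H^s}\geq c\,\sigma(t)^\alpha\qquad\text{for all sufficiently large }t .
$$
\end{theorem}

For the cubic equation, every $\dot H^s$ norm with $s>2$ thus tends to infinity. The rate is at least $t^{\frac{s-2}6-}$ on the line and $(\log t)^{\frac{s-2}6-}$ in the plane. The data may be large or arbitrarily small, and no symmetry is assumed.

The question whether a defocusing Hamiltonian equation can have smooth solutions with unbounded Sobolev norms goes back to Bourgain \cite{Bo1,Bo2}, who raised it in the periodic setting. In \cite{Bo1} he proved polynomial upper bounds, and he produced growing solutions for a wave equation with a spectrally modified Laplacian. Arbitrarily large finite growth for the cubic Schr\"odinger equation on $\mathbb T^2$ was obtained in \cite{CKSTT}. Unbounded orbits are known for the Szeg\H o equation \cite{Po,GG}, for the Calogero--Moser derivative Schr\"odinger equation \cite{GL}, and for the cubic Schr\"odinger equation on $\R\times\mathbb T^2$ \cite{HPTV}. The recent preprint \cite{Ch} constructs them on $\mathbb T^2$. All these results concern particular or generic data. To our knowledge, no smooth solution of \eqref{NLW} with unbounded $\dot H^s$ norm, $s>1$, was known in the energy subcritical range.

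We deduce Theorem~\ref{main} from the following description of the solution at a bounded distance from the light cone.

\begin{theorem}\label{zone}
Let $u$ be as in Theorem~\ref{main} and let
\begin{equation}\label{gamma}
\frac4{(p-1)(p+3)}<\gamma<1 .
\end{equation}
There are $c,Y>0$ with the following property. For every sufficiently large $t$ there is $\ell\geq t-Y$ such that
\begin{equation}\label{two}
\|\nabla u(t)\|_{L^2(\Omega)}^2\geq c\,\sigma(t)^{-\gamma},\qquad
\|\nabla u(t)\|_{L^2(\Omega)}^2\geq c\,\sigma(t)\,\|u(t)\|_{L^2(\Omega)}^{p+1}.
\end{equation}
Here $\Omega=\{|x|\geq\ell\}$ if $d=2$, and $\Omega$ is one of the half-lines $\{\pm x\geq\ell\}$ if $d=1$.
\end{theorem}

The first inequality says that the energy cannot leave the neighbourhood of the cone too quickly. The second one forces the energy which is still there to sit at high frequencies.

The proof uses three weighted identities on the cones $\{t-|x|=y\}$, truncated at a time $T$. They involve a weighted energy flux $W(y)$ and a quadratic quantity $Q(y)\geq0$. If the boundary terms at time $T$ are neglected, then $Q/W$ decreases at a fixed rate as $y$ increases. This cannot go on for long. Hence the boundary terms become comparable to $W$ for some bounded value of $y$, and this gives \eqref{two}.

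The multipliers behind these identities are classical. The one which produces $Q$ is an $r$-weighted multiplier of the type introduced by Dafermos and Rodnianski \cite{DR}. The closest work is that of Wei and Yang \cite{WY1}, who answered a question of Lindblad and Tao \cite{LT} on pointwise decay. They combine multipliers with power weights in the two null variables, under a discriminant condition similar to \eqref{gamma}, in order to bound the solution from above. We use the identities to obtain lower bounds, through a variant of the concavity method of Levine \cite{Le}.

We do not treat the range $1<s\leq s_p$, and we do not prove that the rates are optimal.

\subsection{Polynomial growth for generic data in the plane}
Once the support condition is dropped, the growth in the plane can be much faster than logarithmic. Let $X=\bigcap_kH^k(\R^2)\times H^k(\R^2)$, with its Fr\'echet topology. The cubic equation defines a global continuous flow on $X$.

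\begin{theorem}\label{generic}
Let $d=2$ and $p=3$. There is a dense $G_\delta$ subset of $X$ such that, for data in this set,
$$
\limsup_{t\to+\infty}\,t^{-\alpha}\|u(t)\|_{\dot H^s}=\infty\qquad\text{for all }s>2\text{ and all }\alpha<\frac{s-2}{12}.
$$
\end{theorem}

The proof transplants a one dimensional solution to the plane by a scaling and a Lorentz boost. Boosts were used in this way, for questions of low regularity, by Lindblad and Sogge \cite{LS}. We conclude by a Baire category argument, as in \cite{Ha,GG}.

Section~\ref{sred} derives Theorem~\ref{main} from Theorem~\ref{zone}, which is proved in Section~\ref{szone}. Section~\ref{sgen} contains the proof of Theorem~\ref{generic}.

\section{Reduction to estimates near the light cone}\label{sred}
We need an interpolation inequality in which the two lower norms are taken over the same set.

\begin{lemma}\label{interp}
Let $s>1$. Let $\Omega$ be a half-line if $d=1$, or the exterior of a disc centered at the origin if $d=2$. For every $f\in H^s(\R^d)$,
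$$
\|\nabla f\|_{L^2(\Omega)}^s\leq C\,\|f\|_{L^2(\Omega)}^{s-1}\,\|f\|_{\dot H^s(\R^d)},
$$
where $C$ depends only on $s$.
\end{lemma}

\begin{proof}
Let $d=2$ and let $\Gamma$ be one of the four closed quadrants. Choose $\phi\in C_c^\infty(\R^2)$, supported in $\Gamma$, with integral $1$ and with vanishing moments of orders $1,\dots,\lceil s\rceil$. For $\mu>0$ set
$$
S_\mu f(x)=\int f(x+\mu x')\phi(x')\,dx' .
$$
The symbol of $1-S_\mu$ is $O(|\mu\xi|^{s-1})$, so that $\|\nabla(f-S_\mu f)\|_{L^2}\lesssim\mu^{s-1}\|f\|_{\dot H^s}$. If $x\in\Omega\cap\Gamma$ and $x'\in\Gamma$, then $x+\mu x'\in\Omega$. Putting the derivative on $\phi$, we get $\|\nabla S_\mu f\|_{L^2(\Omega\cap\Gamma)}\lesssim\mu^{-1}\|f\|_{L^2(\Omega)}$. Summing over the quadrants gives
$$
\|\nabla f\|_{L^2(\Omega)}\lesssim\mu^{-1}\|f\|_{L^2(\Omega)}+\mu^{s-1}\|f\|_{\dot H^s},
$$
and we optimize in $\mu$. For $d=1$ we argue in the same way, with $\phi$ supported in the half-line $\R_\pm$ which points in the direction of $\Omega$.
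\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Omega$ be given by Theorem~\ref{zone} and put $N=\|\nabla u(t)\|_{L^2(\Omega)}$. By Lemma~\ref{interp} and \eqref{two},
\begin{equation}\label{deduce}
\|u(t)\|_{\dot H^s}\gtrsim N^s\Big(\frac{\sigma(t)}{N^2}\Big)^{\frac{s-1}{p+1}}\gtrsim\sigma(t)^{\alpha(\gamma)},\qquad
\alpha(\gamma)=\frac{s-1}{p+1}-\gamma\,\frac{s(p-1)+2}{2(p+1)} .
\end{equation}
In the last step we used that the total power of $N$ is positive. As $\gamma$ decreases to $\frac{4}{(p-1)(p+3)}$, the exponent $\alpha(\gamma)$ tends to
$$
\frac{(s-1)(p-1)(p+3)-2s(p-1)-4}{(p+1)(p-1)(p+3)}=\frac{s-s_p}{p+3}.
$$
We can therefore choose $\gamma$ with $\alpha(\gamma)\geq\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{zone}}\label{szone}
We begin with the differential inequality which is common to both dimensions. Then we treat the line, where the identities have no interior error terms, and finally the plane. Throughout this section,
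$$
a=\frac{(p+1)^2}4,\qquad b=1+\frac1\gamma .
$$
The lower bound in \eqref{gamma} says exactly that $b<a$.

\subsection{A differential inequality}
\begin{lemma}\label{ode}
There are $\delta,\eta>0$, depending only on $a$ and $b$, with the following property. Let $V,K,W,Q,B$ be nonnegative functions on $[y_1,y_2]$. Assume that $W,Q,B$ are $C^1$, that $B'\geq0$, and that
\begin{align}
W'+B'&\geq K,\label{h1}\\
Q'&\leq b(2V-W)+3\sqrt{QB'},\label{h2}\\
\sqrt a\,V&\leq\sqrt{QK}+\sqrt{QB'}+B.\label{h3}
\end{align}
If $Q(y_1)<\delta\,(y_2-y_1)\,(W+B)(y_1)$, then $B(y_*)\geq\eta\,(W+B)(y_*)$ for some $y_*\in[y_1,y_2]$.
\end{lemma}

\begin{proof}
Suppose that $B<\eta(W+B)$ on the whole interval. For $\Lambda>0$ let $J=W+(1+\Lambda)B$. Then $J>0$ and
$$
J'\geq K+\Lambda B',\qquad \frac BJ\leq\eta,\qquad \frac WJ\geq1-(1+\Lambda)\eta .
$$
Write $k=\sqrt{QK}/J$ and $m=\sqrt{QB'}/J$. By \eqref{h2} and \eqref{h3},
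\begin{align*}
\Big(\frac QJ\Big)'&\leq\frac{2b}{\sqrt a}(k+m+\eta)-b+b(1+\Lambda)\eta+3m-k^2-\Lambda m^2\\
&\leq\frac{b^2}a-b+\frac1{4\Lambda}\Big(3+\frac{2b}{\sqrt a}\Big)^2+\eta\Big(\frac{2b}{\sqrt a}+b(1+\Lambda)\Big).
\end{align*}
Let $\delta=\frac12(b-b^2/a)>0$. If $\Lambda$ is chosen large and then $\eta$ small, the last line is at most $-\delta$. Since $Q(y_1)/J(y_1)<\delta(y_2-y_1)$, we get $Q(y_2)<0$, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{zone} for $d=1$}\label{sline}
Let the data be supported in $[-R,R]$. The solution cannot vanish on both sets $\{t\geq0,\ t\pm x\geq R\}$, since it would then vanish for $t\geq R$. After a reflection and a translation in $x$, we may therefore assume that $u=0$ on $\{x\geq|t|\}$ and that $u$ is not identically zero on $\{t>|x|\}$. Write
$$
u(t,x)=v(y,r),\qquad y=t-x,\qquad r=\frac{t+x}2 .
$$
Then $v$ is smooth on $\R^2$, it vanishes on $\{y\leq0,\ r\geq0\}$, and
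\begin{equation}\label{null}
2z_r+v^p=0,\qquad\text{where }z=v_y .
\end{equation}
Moreover, there is $y_1>0$ such that $v(y_1,\cdot)$ is not identically zero on $(0,\infty)$.

The line $\{t=T\}$ is $\{r=T-y/2\}$. Theorem~\ref{zone} for $d=1$ is thus the case $\kappa=1/2$ of the next statement. The other values of $\kappa$ will serve in Section~\ref{sgen}.

\begin{proposition}\label{slope}
There are $c,Y>0$ such that, for all large $T$ and uniformly in $\kappa\in[0,\frac12]$, the function $f(y)=v(y,T-\kappa y)$ satisfies
$$
\|f'\|_{L^2(0,y_*)}^2\geq c\,T^{-\gamma},\qquad \|f'\|_{L^2(0,y_*)}^2\geq c\,T\,\|f\|_{L^2(0,y_*)}^{p+1}
$$
for some $y_*=y_*(T,\kappa)\in(0,Y]$.
\end{proposition}

\begin{proof}
Let $Y=y_1+(b+3)y_1/\delta$ and $T\geq Y$. For $0\leq y\leq Y$, the number $\ell(y)=T-\kappa y$ lies in $[T/2,T]$. A subscript $\ell$ means evaluation at $r=\ell(y)$. We use the weights
$$
w=r^\gamma,\qquad h=\frac{w^2}{w'}=\frac{r^{\gamma+1}}\gamma,\qquad\text{so that }h'=bw,
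$$
and we define
\begin{gather*}
W=V=\int_0^\ell wF\,dr,\qquad K=\int_0^\ell w'z^2\,dr,\qquad Q=\int_0^\ell\frac{((wv)_r)^2}{w'}\,dr,\\
B(y)=\int_0^y\big[w(z^2+\kappa^2v_r^2+F)\big]_\ell\,dy',\qquad\beta=[wv^2]_\ell .
\end{gather*}
We check the three inequalities of Lemma~\ref{ode}.

By \eqref{null} we have $F_y=-(z^2)_r$. Hence $W'=K-[w(z^2+\kappa F)]_\ell$, which gives \eqref{h1}.

Next, $((wv)_r)^2/w'=hv_r^2+(wv^2)_r$, so that
$$
Q=\int_0^\ell hv_r^2\,dr+\beta .
$$
Equation \eqref{null} also gives $(v_r^2)_y=-F_r$, and therefore
\begin{equation}\label{rp1}
\frac d{dy}\int_0^\ell hv_r^2\,dr+\big[h(F+\kappa v_r^2)\big]_\ell=bV .
\end{equation}
Since $f'=[z-\kappa v_r]_\ell$ and $w(\ell(y))$ is nonincreasing, we have $\beta'\leq2\sqrt{2\beta B'}$. Together with \eqref{rp1} and $\beta\leq Q$, this gives \eqref{h2}. As $\beta(0)=0$, the same bound and the Cauchy--Schwarz inequality yield
\begin{equation}\label{beta1}
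\beta(y)\leq2yB(y).
\end{equation}

Finally, we multiply \eqref{null} by $wv$ and integrate:
$$
(p+1)V=2\int_0^\ell(wv)_r\,z\,dr-2[wvz]_\ell\leq2\sqrt{QK}+2\sqrt{\beta B'} .
$$
This gives \eqref{h3}.

By the choice of $y_1$, there is $c_0>0$ such that $W(y_1)\geq c_0$ for all large $T$. The function $W+B$ is nondecreasing by \eqref{h1}. Hence \eqref{rp1} and \eqref{beta1} imply
$$
Q(y_1)\leq(b+2)\,y_1\,(W+B)(y_1).
$$
Lemma~\ref{ode} therefore applies on $[y_1,Y]$. It provides $y_*$ such that
\begin{equation}\label{stop1}
B(y_*)\geq\eta\sup_{[0,y_*]}W\geq\eta c_0 .
\end{equation}

Put $E=\int_0^{y_*}[z^2+\kappa^2v_r^2+F]_\ell\,dy$. Then $B(y_*)$ is comparable to $T^\gamma E$, so $E\gtrsim T^{-\gamma}$. Integrating \eqref{rp1} over $[0,y_*]$ and using \eqref{stop1}, we find
\begin{equation}\label{good1}
\int_0^{y_*}[F+\kappa v_r^2]_\ell\,dy\lesssim T^{-\gamma-1}B(y_*)\lesssim\frac ET .
\end{equation}
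Since $z^2\leq2(f')^2+2\kappa^2v_r^2$ at $r=\ell$, it follows that $E\leq2\|f'\|_{L^2(0,y_*)}^2+CE/T$. Thus $E\lesssim\|f'\|^2_{L^2(0,y_*)}$ for large $T$, which proves the first claim. The second one follows from \eqref{good1} and H\"older's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{zone} for $d=2$}
Now $p=3$ and $a=4$. Let the data be supported in $\{|x|\leq R\}$, let $(r,\theta)$ be polar coordinates, and set
$$
v(y,x)=u(y+r,x),\qquad D=\partial_r+\frac1{2r},\qquad z=v_y-\frac12v_r,\qquad G=\frac12|\nabla v|^2+F .
$$
Thus $v_r=u_t+u_r$ and $z=\frac12(u_t-u_r)$, and $G$ is the density of the energy flux through the cone $\{t-r=y\}$. The equation and the energy density become
\begin{equation}\label{bondi}
2Dv_y=\Delta v-v^3,\qquad e=z^2-\frac14v_r^2+G .
\end{equation}
In particular $z^2\leq e$. Note also that $v(-R,\cdot)$ is supported in $\{r\leq R\}$.

We introduce a large parameter $\rho\geq R+2$, and we take
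$$
T\geq4\rho,\qquad -R\leq y\leq\rho,\qquad \ell=\ell(y)=T-y .
$$
The symbols $\int$ and $\oint$ without bounds denote integration over the disc $\{r<\ell\}$ and over the circle $\{r=\ell\}$. This circle lies in the slice $\{t=T\}$. Until $\rho$ is fixed in Step~3 below, all constants are independent of $\rho$ and $T$.

The function $v$ is smooth for $r>0$. Near $r=0$ the functions $v$, $v_y$, $\nabla v$, $\nabla v_y$ and $r\nabla^2v$ are bounded, so the origin does not contribute to our integrations by parts. In particular
\begin{equation}\label{skew}
\int(f_1Df_2+f_2Df_1)=\oint f_1f_2
\end{equation}
for the functions $f_1,f_2$ which occur below.

By \eqref{bondi}, $G_y=\operatorname{div}(v_y\nabla v-v_y^2\,x/r)$. Since $v_y^2-v_yv_r=z^2-\frac14v_r^2$, we get for every smooth weight $w(r)$
\begin{equation}\label{id1}
\frac d{dy}\int wG=\int w'\Big(z^2-\frac14v_r^2\Big)-\oint we .
\end{equation}
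The case $w=1$ corresponds to the usual flux identity
\begin{equation}\label{flux}
\int G+\int_{|x|>\ell}e(T,x)\,dx=E_0 .
\end{equation}
In particular $\int v^4\leq4E_0$.

Our second identity holds for every smooth weight $g(r)$, with $h=rg$:
\begin{equation}\label{id2}
\begin{split}
\frac d{dy}\int h(Dv)^2={}&\int\Big(rg'F-\frac{g+rg'}2\,v_r^2-\frac{g-rg'}2\,\frac{v_\theta^2}{r^2}+\frac{\Delta g}4\,v^2\Big)\\
&-\oint\Big(h\Big(\frac{(Dv)^2}2+\frac{v_\theta^2}{2r^2}+F\Big)+\frac{g+2rg'}{8r}\,v^2\Big).
\end{split}
\end{equation}
Indeed, by \eqref{bondi} the left hand side equals $\int(hv_r+\frac g2v)(\Delta v-v^3)-\oint h(Dv)^2$, and
\begin{align*}
\int hv_r\Delta v&=\oint\frac h2\Big(v_r^2-\frac{v_\theta^2}{r^2}\Big)-\int\frac{rg'}2\Big(v_r^2-\frac{v_\theta^2}{r^2}\Big),\\
\int\frac g2\,v\Delta v&=\oint\Big(\frac g2vv_r-\frac{g'}4v^2\Big)-\int\frac g2|\nabla v|^2+\int\frac{\Delta g}4v^2,\\
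-\int\Big(hv_r+\frac g2v\Big)v^3&=-\oint hF+\int rg'F .
\end{align*}
The boundary terms are collected by means of $\frac12v_r^2+\frac{vv_r}{2r}=\frac12(Dv)^2-\frac{v^2}{8r^2}$.

We first use \eqref{id2} to show that, on most cones, the flux consists mainly of potential energy located at $r\gg\rho$. The quantity $\mathcal N$ below will control the interior error terms.

\begin{lemma}\label{near}
Let
$$
\mathcal N(y)=\int\Big(|\nabla v|^2+\frac{\rho^2}{\rho^2+r^2}\,F\Big)+\frac1\rho .
$$
Then $\int_{-R}^\rho\mathcal N(y)\,dy\lesssim\log\rho$.
\end{lemma}

\begin{proof}
We apply \eqref{id2} with $g=2+\frac12\log\frac{\rho^2+r^2}{1+r^2}$. We have $g\geq2$ and
$$
-1\leq rg'\leq-\frac34\,\frac{r^2}{1+r^2}\,\frac{\rho^2}{\rho^2+r^2},\qquad
\Delta g=\frac{2\rho^2}{(\rho^2+r^2)^2}-\frac2{(1+r^2)^2}.
$$
Thus $g\pm rg'\geq1$, and the integrand on the circle is nonnegative. The positive part of $\Delta g$ is handled by
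\begin{equation}\label{lot}
\int\frac{v^2}{(\rho+r)^2}\leq\big\|(\rho+r)^{-2}\big\|_{L^2(\R^2)}\Big(\int v^4\Big)^{1/2}\lesssim\frac1\rho .
\end{equation}
At $y=-R$ we have $\int h(Dv)^2\lesssim\log\rho$. Integrating in $y$, we obtain
$$
\int_{-R}^\rho\int\Big(|\nabla v|^2+\frac{v^2}{(1+r^2)^2}+\frac{r^2}{1+r^2}\,\frac{\rho^2}{\rho^2+r^2}\,F\Big)\,dy\lesssim\log\rho .
$$
It remains to control $F$ on the unit disc. There we have $\|v\|_{L^4}^4\leq2\sqrt{E_0}\,\|v\|_{L^4}^2\lesssim\|v\|_{H^1}^2$, and the lemma follows.
\end{proof}

\smallskip
\noindent\emph{Step 1: the weights and the three inequalities.}
Fix a smooth function $\omega$ on $[0,\infty)$ such that $\omega'>0$ on $(0,\infty)$, $\omega(r)=r^2$ near $0$, and $\omega(r)=(\log r)^\gamma$ for $r\geq3$. From now on
$$
w(r)=\omega(r/\rho),\qquad h=\frac{w^2}{w'},\qquad g=\frac hr .
$$
The weight $g$ is a fixed smooth function of $r/\rho$. It equals $\frac12(r/\rho)^2$ near $0$ and $\frac1\gamma(\log\frac r\rho)^{\gamma+1}$ for $r\geq3\rho$. Consequently:
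\begin{itemize}
\item $w'\lesssim\rho^{-1}$ and $|\Delta g|\lesssim(\rho+r)^{-2}$ everywhere;
\item $w+g+|rg'|\lesssim1$ for $r\leq \exp(4)\rho$;
\item $w\geq1$ and $rg'=bw$ for $r\geq3\rho$;
\item $g\pm rg'\geq bw$ for $r\geq \exp(4)\rho$.
\end{itemize}
We define
\begin{gather*}
V=\int wF,\qquad W=\int wG,\qquad K=\int w'z^2,\qquad Q_0=\int\frac{(D(wv))^2}{w'},\\
B_0(y)=\int_{-R}^y\oint we\;dy',\qquad\beta=\oint wv^2 .
\end{gather*}

Identity \eqref{id1} gives
\begin{equation}\label{a1}
W'+B_0'\geq K-C_1\rho^{-1}\mathcal N .
\end{equation}

Next we use \eqref{id2}. For $r\geq \exp(4)\rho$, the first three terms of the interior integrand add up to at most $bw(F-\frac12|\nabla v|^2)=bw(2F-G)$. For $r\leq \exp(4)\rho$ the same bound holds up to an error $O(G)$, whose integral is $O(\mathcal N)$. The fourth term contributes $O(\mathcal N)$ by \eqref{lot}. On the circle we have $g'\geq0$ and $\frac12(Dv)^2+\frac{v^2}{8r^2}\geq\frac14v_r^2$. After increasing $C_1$, we arrive at
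\begin{equation}\label{a2}
\frac d{dy}\int h(Dv)^2+\frac12\oint hG\leq b(2V-W)+C_1\mathcal N .
\end{equation}
Since $(D(wv))^2/w'=h(Dv)^2+wvDv+vD(wv)$, formula \eqref{skew} shows that
\begin{equation}\label{Q0}
Q_0=\int h(Dv)^2+\beta .
\end{equation}
The factor $\ell\,w(\ell)$ decreases in $y$. Moreover $u_r^2\leq2e$ and $\beta(-R)=0$. As on the line, we infer
\begin{equation}\label{beta2}
\beta'\leq2\sqrt{2\beta B_0'},\qquad\beta(y)\leq2(y+R)B_0(y).
\end{equation}

For the third inequality, we write \eqref{bondi} as
$$
2Dz=\frac{v_r}{2r}+\frac{v_{\theta\theta}}{r^2}-v^3 .
$$
Multiplying by $wv$ and using \eqref{skew}, we get
$$
\int w\Big(v^4+\frac{v_\theta^2}{r^2}\Big)+\int\frac{w'v^2}{4r}=2\int zD(wv)-2\oint wvz+\frac\beta{4\ell}.
$$
Since $z^2\leq e$ and $\ell\geq y+R$, this identity and \eqref{beta2} imply
\begin{equation}\label{a3}
2V\leq\sqrt{Q_0K}+\sqrt{\beta B_0'}+B_0 .
\end{equation}

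We now absorb the errors by setting
$$
B=B_0+\frac{C_1}\rho\int_{-R}^y\mathcal N\,dy',\qquad Q=Q_0+C_1\int_y^\rho\mathcal N\,dy' .
$$
We have $\beta\leq Q_0\leq Q$, $B_0\leq B$ and $B_0'\leq B'$. Hence \eqref{a1}--\eqref{a3} show that \eqref{h1}, \eqref{h2} and \eqref{h3} hold on $[-R,\rho]$. In particular $W+B$ is nondecreasing. By Lemma~\ref{near},
\begin{equation}\label{small}
B-B_0\lesssim\frac{\log\rho}\rho,\qquad Q-Q_0\lesssim\log\rho .
\end{equation}

\smallskip
\noindent\emph{Step 2: the starting point.}
Let $\rho$ be large. By Lemma~\ref{near} there is $y_1\in[0,C\log\rho]$ such that $\mathcal N(y_1)\leq E_0/20$. At this point $\int_{r\leq3\rho}G\leq10\mathcal N\leq E_0/2$. Since $w\geq1$ for $r\geq3\rho$, the flux identity \eqref{flux} gives
\begin{equation}\label{start}
(W+B)(y_1)\geq\frac{E_0}2 .
\end{equation}
At $y=-R$ we have $\int h(Dv)^2\lesssim1$. We integrate \eqref{a2} over $[-R,y_1]$, noting that $2V-W\leq W$. With \eqref{Q0}, \eqref{beta2}, \eqref{small} and \eqref{start}, this yields
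\begin{equation}\label{ratio}
Q(y_1)\lesssim\log\rho+(y_1+R)\,(W+B)(y_1)\lesssim(\log\rho)\,(W+B)(y_1).
\end{equation}

\smallskip
\noindent\emph{Step 3: conclusion.}
We fix $\rho$, independently of $T$, so large that
$$
Q(y_1)<\delta\,(\rho-y_1)\,(W+B)(y_1)\qquad\text{and}\qquad B-B_0\leq\frac{\eta E_0}4 .
$$
This is possible by \eqref{ratio} and \eqref{small}. From now on, constants may depend on $\rho$.

Lemma~\ref{ode} provides $y_*\in[y_1,\rho]$ such that $B(y_*)\geq\eta(W+B)(y_*)\geq\eta E_0/2$. It follows that $B_0(y_*)\geq B(y_*)/2$, and hence
$$
B_0(y_*)\gtrsim1+\sup_{[-R,y_*]}W .
$$
Integrating \eqref{a2} over $[-R,y_*]$, we deduce
$$
\int_{-R}^{y_*}\oint hG\;dy\lesssim B_0(y_*).
$$

Let $\Omega=\{|x|\geq T-y_*\}$ and $E=\int_\Omega e(T,x)\,dx$. The circles $\{r=\ell(y)\}$ with $-R\leq y\leq y_*$ fill an annulus of area $O(T)$, which contains the support of $u(T)$ in $\Omega$. For large $T$, on this annulus, $w$ is comparable to $(\log T)^\gamma$ and $h$ is comparable to $T(\log T)^{\gamma+1}$. The last two estimates therefore give
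\begin{equation}\label{good2}
E\gtrsim(\log T)^{-\gamma},\qquad\int_\Omega G\big|_{t=T}\,dx\lesssim\frac E{T\log T}.
\end{equation}
From $u_t=v_r-u_r$ we get $e\leq\frac32|\nabla u|^2+2G$. Thus $E\lesssim\|\nabla u(T)\|_{L^2(\Omega)}^2$ for large $T$, which proves the first inequality in \eqref{two}. Finally, by the Cauchy--Schwarz inequality and \eqref{good2},
$$
\|u(T)\|_{L^2(\Omega)}^4\lesssim T\int_\Omega u(T,x)^4\,dx\lesssim\frac E{\log T}.
$$
This is the second inequality in \eqref{two}. Theorem~\ref{zone} holds with $Y=\rho$.\qed

\section{Proof of Theorem~\ref{generic}}\label{sgen}
Fix $s>2$ and $0<\alpha<\frac{s-2}{12}$. For $n\geq1$, let $\mathcal O_n\subset X$ be the set of data whose solution satisfies $\|u(t)\|_{\dot H^s}>nt^\alpha$ for some $t\geq n$. This set is open because the flow is continuous. It is enough to prove that it is dense. Indeed, Baire's theorem then gives the result for all rational $s$ and $\alpha$ at once. The other values follow from energy conservation and from the bound $\|u\|_{\dot H^{s'}}\leq\|u\|_{\dot H^1}+\|u\|_{\dot H^s}$ for $1\leq s'\leq s$.

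Fix a function $v$ as in Subsection~\ref{sline}, with $p=3$. Choose $\gamma$ so that the exponent $\alpha'=\alpha(\gamma)$ in \eqref{deduce} satisfies $\alpha'>2\alpha$, and let $Y$ be given by Proposition~\ref{slope}. For $0<\mu\leq1$ and large $T$ we set
$$
\lambda=\mu^2T^{-1/2},\qquad t_*=\frac T{\lambda^2}=\frac{T^2}{\mu^4},\qquad L=\sqrt{2Yt_*}.
$$
By \eqref{null}, the function
$$
U(t,x)=\lambda\,v\Big(t-x_1,\ \lambda^2\,\frac{t+x_1}2\Big)
$$
solves the cubic equation in the plane. Its Cauchy data vanish for $x_1\geq0$.

Take $\chi,\psi\in C_c^\infty(\R)$ with $\chi=1$ on $[-Y,0]$ and $\psi=1$ on $[-2,2]$. Let $u$ be the solution with data
$$
\varphi=\chi(x_1)\,\psi(x_2/L)\,(U,\partial_tU)\big|_{t=0}.
$$
For every $k$ we have, uniformly in $T$,
\begin{equation}\label{data}
\|\varphi\|_{H^k\times H^k}\lesssim_k\lambda L^{1/2}=(2Y)^{1/4}\mu .
\end{equation}

We claim that $u(t_*,x)=U(t_*,x)$ whenever $x_1\geq t_*-Y$ and $|x_2|\leq L$. To see this, let $|x'-x|\leq t_*$. Then $x_1'\geq-Y$. If in addition $|x_2'|\geq2L$, then
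$$
x_1'\geq t_*-Y-\sqrt{t_*^2-L^2}\geq-Y+\frac{L^2}{2t_*}=0 .
$$
The data of $u$ and $U$ therefore agree on the disc $\{|x'-x|\leq t_*\}$, and the claim follows from the finite speed of propagation.

With $\kappa=\lambda^2/2$ and $f(y)=v(y,T-\kappa y)$, we have $U(t_*,x)=\lambda f(t_*-x_1)$. For each $x_2\in[-L,L]$ we apply Proposition~\ref{slope}, and then Lemma~\ref{interp} on the half-line $\{x_1\geq t_*-y_*\}$. As in \eqref{deduce}, we find $\|u(t_*,\cdot,x_2)\|_{\dot H^s(\R)}\gtrsim\lambda T^{\alpha'}$. Hence
\begin{equation}\label{strip}
\Big(\int_{-L}^L\|u(t_*,\cdot,x_2)\|_{\dot H^s(\R)}^2\,dx_2\Big)^{1/2}\gtrsim\mu T^{\alpha'}=\mu^{1+2\alpha'}\,t_*^{\alpha'/2}.
\end{equation}
For each $\mu$, we choose $T$ so large that $t_*\geq n$ and that the left hand side of \eqref{strip} exceeds $nt_*^\alpha$.

Now let $\varphi_0\in X$ have compact support. We translate $\varphi$ in the $x_2$ direction, so far that the solutions with data $\varphi_0$ and $\varphi$ are supported in disjoint horizontal strips for $0\leq t\leq t_*$. On this time interval their sum is the solution with data $\varphi_0+\varphi$. By Plancherel's theorem, its $\dot H^s(\R^2)$ norm at time $t_*$ is at least the left hand side of \eqref{strip}. Thus $\varphi_0+\varphi\in\mathcal O_n$. By \eqref{data}, $\varphi\to0$ in $X$ as $\mu\to0$. Since compactly supported data are dense in $X$, the set $\mathcal O_n$ is dense.\qed

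\end{document}
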